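\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hK}{\widehat{\mathcal{K}}}
\newcommand{\as}{\mathfrak{a}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Symmetry of Ancient Flows]{Rotational Symmetry of Ancient Mean Curvature Flows Asymptotic to Cylinders over Quadratic Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

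\begin{abstract}
We prove that an ancient mean curvature flow asymptotic to the product of a minimal quadratic cone $C_{p,q}$ with $\R^k$ is $O(p+1)\times O(q+1)$-invariant. This holds for all $p,q\ge1$ and $k\ge0$. The flow may be singular and may cross the cone, and no stability or convexity is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A family of hypersurfaces $M_t\subset\R^{n+1}$ is a mean curvature flow if its normal velocity equals its mean curvature vector. The flow is ancient if it is defined on an interval $(-\infty,T)$. Ancient flows arise as blow-up limits at singularities, and they include minimal hypersurfaces and translators. The subsequential limits of the flows $\{R^{-1}M_{R^2t}\}_{t<0}$ as $R\to\infty$ are called the blow-downs of the flow.

This article concerns ancient flows whose blow-down is the static cone
\begin{equation}\label{cone}
\cC=C_{p,q}\times\R^k=\{(x,y,z)\in\R^{p+1}\times\R^{q+1}\times\R^k : q|x|^2=p|y|^2\},
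\end{equation}
where $p,q\ge1$, $k\ge0$ and $n=p+q+k+1$. The family $C_{p,q}$ contains the Simons cone and the cone over the Clifford torus, and it provides the basic examples of singular tangent flows \cite{Vel}. We call an ancient flow \emph{asymptotic to $\cC$} if it has finite entropy and each of its blow-downs is a rotation of $\cC$ with multiplicity one. The rotation may depend on the sequence of scales.

The first question in the classification of these flows is whether they have the rotational symmetries of $C_{p,q}$. We show that they do. Since blow-up limits need not be smooth, we work with Brakke flows. The terminology is recalled in Section \ref{ss:reg}, and every smooth properly embedded flow belongs to the class considered.

\begin{thm}\label{main}
Let $p,q\ge1$ and $k\ge0$. Let $\{M_t\}_{t<T}$ be the support of an ancient, unit-regular, cyclic, integral Brakke flow asymptotic to $C_{p,q}\times\R^k$. Then, after a fixed rigid motion of $\R^{n+1}$, every $M_t$ is invariant under $O(p+1)\times O(q+1)$, and the flow is smooth away from the $k$-plane $\{x=y=0\}$.
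\end{thm}

\begin{rem}
Such a flow need not be static \cite{SoSt}, and it need not split off the factor $\R^k$, as the minimal graph of Bombieri--De Giorgi--Giusti \cite{BDG} shows. We do not attempt to classify the invariant flows.
\end{rem}

For static flows the theorem reads as follows.

\begin{cor}\label{minimal}
Let $M\subset\R^{n+1}$ be a smooth properly embedded minimal hypersurface, or more generally a stationary integral $n$-varifold with no boundary mod $2$. Suppose that $M$ has Euclidean volume growth and that its tangent cones at infinity are rotations of $C_{p,q}\times\R^k$ with multiplicity one. Then $M$ is $O(p+1)\times O(q+1)$-invariant after a rigid motion, and its singular set lies in a $k$-plane.
\end{cor}

\begin{rem}
For $C_{3,3}$ and $C_{2,4}$ it suffices to assume that one tangent cone at infinity has this form, by Huang--Zhao \cite[Theorem 1.4]{HZ}.
\end{rem}

The proof is local. It also shows that a flow becomes symmetric at a power rate near a singularity modeled on $\cC$.

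\begin{thm}\label{local}
Suppose that every tangent flow at $(0,0)$ of a unit-regular, cyclic, integral Brakke flow agrees for $t<0$ with a rotation of $\cC$ of multiplicity one. Then these rotated cones all coincide, say with $\cC$. There are $\sigma'=\sigma'(p,q,k)>0$ and $C<\infty$ such that, near $(0,0)$ and for $t<0$,
\[
|\ip{JX}{\nu}|\le C|J|\,(|X|+\sqrt{-t})^{1+\sigma'}
\qquad\text{for all } J\in\mathfrak{so}(p+1)\oplus\mathfrak{so}(q+1)
\]
at every regular point $(X,t)$ with unit normal $\nu$, and $|x|+|y|\le C(|X|+\sqrt{-t})^{1+\sigma'}$ at every singular point.
\end{thm}

For $k=0$, minimal hypersurfaces asymptotic to $C_{p,q}$ were classified by Simon--Solomon \cite{SS} and Mazet \cite{Maz}. For $k\ge1$, the rigidity results known to us concern area-minimizing cones and need a further hypothesis. Edelen--Sz\'ekelyhidi \cite{ES} treat hypersurfaces on one side of the cone. The preprint \cite{UBDG} proves uniqueness of the Bombieri--De Giorgi--Giusti example among entire graphs with the same blow-down. Huang--Zhao \cite{HZ} determine the leading term at infinity for $C_{3,3}\times\R^k$ and $C_{2,4}\times\R^k$, and obtain rigidity when the distance to the cone is $o(R^{1/3})$. Near a singular point, Sz\'ekelyhidi \cite{Sz} describes minimal hypersurfaces with tangent cone $C_{p,q}\times\R$ in high dimensions, taking the symmetry as an assumption.

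For flows, Park \cite{Park1,Park2} classified the one-sided ancient solutions asymptotic to an area-minimizing $C_{p,q}$, and Song--Stolarski \cite{SoSt} constructed invariant ones that cross the cone. Uniqueness of tangent flows of this type is studied by Fang--Han \cite{FH}. Theorem \ref{main} needs no one-sidedness, allows every $k$, and covers the unstable cones $p+q\le5$. The analogous symmetry for flows asymptotic to round cylinders is a central part of their classification; see \cite{BC,ADS,CHH,CHHW,BL}.

Our proof is a localized form of the parabolic moving plane method. That method was developed for geometric flows by Chow--Gulliver \cite{CG}. It was applied to ancient flows in \cite{CHH,CHHW}, and to flows out of double cones by Chen \cite{Chen}. In the present situation there is no place to start the planes, because the region where nothing is known about the flow extends to infinity along $\R^k$ and backwards in time.

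We therefore restate reflection in terms of the cut locus, the set of centers of the maximal balls in one side $\Omega_t$ of $M_t$. Suppose $\Omega_t$ is the union of these balls. If their centers lie to the left of a plane, then the part of $\Omega_t$ to the right of the plane reflects into $\Omega_t$. If their centers lie in an affine subspace, then $\Omega_t$ is rotationally symmetric about that subspace. Thus moving a plane amounts to a maximum principle for \emph{affine} functions of the center. In Section \ref{s:mp} we prove a maximum principle for \emph{nonlinear} functions of the center, the radius and time, which can be localized. It shows that the centers of small balls are controlled by the centers of large balls, and those touch the flow only where it is a small graph over $\cC$. In Section \ref{s:sym} we deduce that the cut locus becomes flatter from one scale to the next.

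The idea of improving symmetry from scale to scale is that of the neck improvement theorem of Brendle--Choi \cite{BC}. The calculations in Steps 4 and 5 of Proposition \ref{mp} are a version of the inscribed radius inequality of Andrews \cite{And} and Brendle \cite{Bre}. At singular points we use the Hopf lemma of Choi--Haslhofer--Hershkovits--White \cite{CHHW}.

\section{Preliminaries}

\subsection{Notations}
We write $B_r(c)$ for the open ball in $\R^{n+1}$ and put $Q_R=\overline{B}_R(0)\times[-R^2,0)$. Unless stated otherwise, constants $C$ depend only on $p,q,k$. On a smooth flow with unit normal $\nu$, the shape operator is $A=-\nabla\nu$, and $\Box=\partial_t-\Delta$, where $\partial_t$ is taken along the normal motion. If $P$ is the position vector and $Z$ is a Killing field, then
\begin{equation}\label{evol}
\Box P=0,\qquad \Box\nu=|A|^2\nu,\qquad \Box A=|A|^2A,\qquad \Box\ip{Z}{\nu}=|A|^2\ip{Z}{\nu}.
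\end{equation}
For a function $\Phi$ on spacetime we have $\Box\Phi=\Phi_t-\tr_{\nu^\perp}D^2\Phi$.

\subsection{Regularity of Brakke Flows}\label{ss:reg}
We denote both an integral Brakke flow and its closed spacetime support by $\cM$, and the time slices of the support by $M_t$. A point of $\cM$ is \emph{regular} if the flow is smooth with multiplicity one in a spacetime neighborhood of it, and \emph{singular} otherwise. The flow is \emph{unit-regular} if all points of Gaussian density one are regular. It is \emph{cyclic} if almost every time slice has no boundary mod $2$. Both properties pass to limits \cite{SW,W09}. By the local regularity theorem \cite{Bra,W05,SW}, a convergent sequence of unit-regular flows converges smoothly near the regular points of its limit.

Let $U$ be a ball or $\R^{n+1}$, and let $I$ be an open interval. We call a flow in $U\times I$ \emph{admissible} if it is integral, unit-regular and cyclic, and its Gaussian density is less than $2$ everywhere. The density of $\cC$ is less than $2$ by Crofton's formula: almost every great circle meets the link of $C_{p,q}$ in at most four points, and an open set of great circles misses it. So the flow in Theorem \ref{main} is admissible by Huisken's monotonicity formula. The flow in Theorem \ref{local} is admissible near $(0,0)$ by upper semicontinuity of the density.

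A cyclic stationary integral cone of density less than $2$ which splits off $\R^{n-1}$ is a hyperplane. The same is then true if it splits off $\R^{n-2}$, since the link of its cross-section is a geodesic network without vertices. The stratification theorem \cite{W97} therefore gives two facts about admissible flows:
\begin{enumerate}[label=(\roman*)]
\item the time $-1$ slice of each tangent flow is smooth with multiplicity one outside a set of dimension at most $n-3$;
\item the singular set has parabolic, and hence Euclidean, Hausdorff dimension at most $n-1$.
\end{enumerate}
By (ii), the complement of the singular set in $U\times I\subset\R^{n+2}$ is simply connected. The regular set is a properly embedded hypersurface in this complement, and it is dense in $\cM$. Counting intersections mod $2$, we split $(U\times I)\setminus\cM$ into two disjoint open sets which lie on opposite sides of $\cM$ near every regular point. We call them the \emph{sides} of $\cM$. Each has boundary $\cM$.

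\subsection{Maximum Principles for Brakke Flows}
The first principle is standard.

\begin{lem}\label{barrier}
Let $\Phi$ be a smooth function on spacetime whose restriction to $\cM$ has a local minimum at $(X_0,t_0)$, and suppose $D\Phi\neq0$ there. Then $\Phi_t-\tr_{(D\Phi)^\perp}D^2\Phi\le0$ at $(X_0,t_0)$.
\end{lem}
\begin{proof}
Suppose not, and normalize $\Phi(X_0,t_0)=0$. Replace $\Phi$ by $\Phi-L\Phi^2+|X-X_0|^4+(t-t_0)^2$ with $L$ large. Then the minimum is strict, and $\Phi_t-\tr_\Pi D^2\Phi>0$ near the point for every $n$-plane $\Pi$. For small $\varepsilon>0$, Brakke's inequality applied locally to $\psi=(\varepsilon-\Phi)_+^4$ gives $0\le\iint(\psi_t-\tr_{TM_t}D^2\psi)<0$.
\end{proof}

The second is the Hopf lemma without smoothness assumption of \cite[Section 3]{CHHW}, in the special case of a self-shrinking flow and its mirror image.

\begin{thm}[\cite{CHHW}]\label{hopf}
Let $\Sigma$ be the time $-1$ slice of a tangent flow of an integral Brakke flow, and suppose that $\Sigma$ is smooth with multiplicity one outside an $\mathcal H^{n-1}$-null set. Let $\mathbb H$ be an open half-space with $0\in\partial\mathbb H$, and let $S$ be the reflection in $\partial\mathbb H$. If $\reg\Sigma\cap\mathbb H$ and $S(\reg\Sigma)\cap\mathbb H$ are disjoint, then $\Sigma$ is a hyperplane.
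\end{thm}

\subsection{The Cut Locus}
Fix an admissible flow and one of its sides $\Omega$, with time slices $\Omega_t$. Put $d_t=\dist(\cdot,M_t\cup\partial U)$. All the balls we use will have closure in $U$, so $\partial U$ plays no role. A \emph{minimizing segment} joins a point $c\in\Omega_t$ to a nearest point of $M_t$, and these nearest points are the \emph{contact points} of $c$. We call $c$ a \emph{cut point} if it is not an interior point of any minimizing segment. A point which is not a cut point has exactly one contact point. Set
\begin{align*}
\cK&=\{(c,d_t(c),t) : c\text{ is a cut point of }\Omega_t\},\\
\hK&=\overline{\cK}\cup\{(P,0,t) : (P,t)\text{ is singular}\}.
\end{align*}
We write $\hK_R$ for the set of $(c,r,t)\in\hK$ with $(c,t)\in Q_R$.

At a regular point $(P,t)$ we let $\nu$ point into $\Omega_t$. The \emph{inscribed radius} $\bar r(P,t)$ is the supremum of the $r$ with $B_r(P+r\nu)\subset\Omega_t$. If it is finite, then $(P+\bar r\nu,\bar r,t)\in\cK$ and $\bar rA\le1$. Since $\bar r$ has a positive lower bound near each regular point, the elements of $\hK$ with $r=0$ are exactly the singular points.

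\begin{lem}\label{dich}
Let $(c_j,r_j,t_j)\in\cK$ converge to $(c,r,t)$. Suppose that contact points $P_j$ of $c_j$ converge to $P$, where $(P,t)$ is regular. Then either $1/r$ is a principal curvature at $P$, or $\partial B_r(c)$ contains a point of $M_t$ other than $P$.
\end{lem}
\begin{proof}
We have $rA\le1$ at $P$. Suppose $rA<1$. Then there are $\varepsilon>0$ and a neighborhood $W$ of $P$ such that, for large $j$, the ball of radius $r_j+\varepsilon$ tangent at $P_j$ misses $M_{t_j}\cap W$. Since $r_j=\bar r(P_j,t_j)$, the point $c_j$ has a contact point outside $W$. Pass to the limit.
\end{proof}

The same proof works for a sequence of flows whose slices converge locally in the Hausdorff sense, and smoothly near $P$.

Let $V$ be an affine subspace of codimension $p+1$, given by $x=0$ in some Euclidean coordinates. The \emph{rotation fields} of $V$ are the fields $J=x_a\partial_{x_b}-x_b\partial_{x_a}$. Since $\ip{J(P+r\nu)}{\nu}$ does not depend on $r$, we have
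\begin{equation}\label{rotbound}
|\ip{J}{\nu}|(P,t)\le\dist(P+\bar r\nu,V)
\end{equation}
whenever $\bar r(P,t)<\infty$. We measure the failure of symmetry about $V$ at scale $R$ by
\[
\as(V,R)=R^{-1}\sup\{\dist(c,V):(c,r,t)\in\hK_R\}.
\]

\subsection{Flows Close to the Cone}
Put
\[
m=p+q,\qquad \alpha=\sqrt{p/m},\qquad \beta=\sqrt{q/m},\qquad \gamma=\alpha/\beta,\qquad \rho=|(x,y)|.
\]
We call $\{\rho=0\}$ the \emph{spine}. The other points of $\cC$ are $P=(\alpha\rho\omega,\beta\rho\omega',z)$ with $\omega\in\Sph^p$ and $\omega'\in\Sph^q$. The normal pointing into $\Omega_\cC=\{|x|<\gamma|y|\}$ is $\nu=(-\beta\omega,\alpha\omega',0)$. The inscribed radius is $\gamma\rho$, and $P+\gamma\rho\nu=(0,\rho\omega'/\beta,z)$. So the cut points of $\Omega_\cC$ are the points of
\[
V_0=\{x=0\}
\]
with $y\ne0$, and the corresponding radius is $\alpha|y|$. No ball in $\Omega_\cC$ touches the spine, since the cone $\Omega_\cC$ contains no half-space.

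We write $\cM^j\to\cC$ if the $\cM^j$ are admissible flows on domains exhausting $\R^{n+1}\times(-\infty,0)$ which converge there, as Brakke flows, to $\cC$ with multiplicity one. In this case $M^j_t\to\cC$ locally in the Hausdorff sense, and locally smoothly away from the spine. Both convergences are uniform for $t\in[-L,0)$, for each $L$. Indeed, Gaussian density ratios at a fixed scale $s$ centered at negative times only involve times before $-s^2$, so the clearing out lemma and the local regularity theorem apply up to $t=0$. The two components of $\R^{n+1}\setminus\cC$ then correspond to different sides of $\cM^j$. The notation $\cM^j\to\cC$ includes the convention that $\Omega^j$ is the side corresponding to $\Omega_\cC$.

\begin{lem}\label{conv}
Suppose $\cM^j\to\cC$.
\begin{enumerate}[label=(\alph*)]
\item If $(P_j,t_j)$ is a bounded sequence of regular points of $\cM^j$, then $\bar r(P_j,t_j)-\gamma\rho(P_j)\to0$.
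\item If $(c_j,r_j,t_j)\in\hK^j$ and $(c_j,t_j)$ is bounded, then $x(c_j)\to0$ and $r_j-\alpha|y(c_j)|\to0$.
\item Fix $R,\tau>0$. For large $j$, if $(c,r,t)\in\hK^j_R$ and $r<\tau$, then $\bar r\le2\tau$ at all regular points in a neighborhood of $\overline B_r(c)\times\{t\}$.
\item If $\as(V_j,1)\to0$ for the flows $\cM^j$, then $V_j\to V_0$.
\end{enumerate}
\end{lem}
\begin{proof}
We pass to convergent subsequences throughout.

(a) Let $P_j\to P$. A limit of open balls in $\Omega^j_{t_j}$ lies in $\Omega_\cC$, so $\lim\bar r(P_j,t_j)\le\gamma\rho(P)$. If $\rho(P)>0$, the limit is positive, and Lemma \ref{dich} rules out a strict inequality.

(b) Let $(c_j,r_j)\to(c,r)$. If $r=0$, then $c\in\cC$, and $c$ lies on the spine by smooth convergence. If $r>0$, we may assume $(c_j,r_j,t_j)\in\cK^j$. Then $B_r(c)\subset\Omega_\cC$, so the contact points of $c_j$ stay away from the spine, and (a) applies to them.

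(c) Otherwise, by (a) and (b), we obtain in the limit a point $c\in V_0$ with $r=\alpha|y(c)|\le\tau$ and a point $P\in\cC\cap\overline B_r(c)$ with $\gamma\rho(P)\ge2\tau$. But $\gamma\rho=r$ on $\cC\cap\overline B_r(c)$.

(d) By (a), each point of $V_0\cap B_1(0)$ is a limit of cut points of $\Omega^j_{-1/2}$.
\end{proof}

\section{A Maximum Principle for the Cut Locus}\label{s:mp}

In this section $\cM$ is an arbitrary admissible flow with a chosen side. For a function $F(c,r,t)$ we write $F_c$ for the gradient in $c$, and $D^2F$ for the Hessian in $(c,r)$.

\begin{prop}\label{mp}
Let $Y_0=(c_0,r_0,t_0)\in\hK$ with $\overline B_{r_0}(c_0)\subset U$. Let $F(c,r,t)$ be smooth for all $(c,r)$ and for $t$ near $t_0$, and suppose that $D^2F((v,1),(v,1))>0$ for every unit vector $v$. Suppose that $F=0$ and $0<F_r<|F_c|$ at $Y_0$, and that:
\begin{enumerate}[label=(\alph*)]
\item $F\le0$ at all points of $\cK$ near $Y_0$;
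\item for all $(P,t)\in\cM$ in a neighborhood of $\overline B_{r_0}(c_0)\times\{t_0\}$, we have $F(P,0,t)\le0$ if $(P,t)$ is singular, while $\bar r<\infty$ and $F(P+\bar r\nu,\bar r,t)\le0$ if $(P,t)$ is regular.
\end{enumerate}
Then $r_0>0$, and there are a regular point $(P_0,t_0)$ with $c_0=P_0+r_0\nu$ and real numbers $s_1,\dots,s_n$ such that
\begin{equation}\label{mpineq}
F_t-r_0|A|^2F_r-\sum_{i=1}^nD^2F(\xi_i,\xi_i)\ge0,\qquad \xi_i=\big((1-r_0A)e_i+s_i\nu,\ s_i\big).
\end{equation}
Here the derivatives of $F$ are taken at $Y_0$, while $A$, $\nu$ and the orthonormal tangent frame $e_i$ are taken at $(P_0,t_0)$.
\end{prop}

\begin{proof}
At regular points put $G(P,r,t)=F(P+r\nu,r,t)$. This function is strictly convex in $r$, and $G_r=\ip{F_c}{\nu}+F_r$.

\smallskip
\emph{Step 1: $r_0>0$.} Suppose $r_0=0$. Then $(c_0,t_0)$ is singular, and we translate it to $(0,0)$. Let $\Sigma$ be the time $-1$ slice of a tangent flow obtained from scales $\lambda_j\to0$. Put $e=F_c(Y_0)\neq0$ and $a=F_r(Y_0)>0$, and let $S$ be the reflection in $e^\perp$.

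Let $P\in\reg\Sigma$ with $\ip eP>0$. There are regular points $(P_j,-\lambda_j^2)$ of $\cM$ with $P_j/\lambda_j\to P$, and along a subsequence their normals converge to a normal $\nu$ of $\Sigma$ at $P$. The convex functions $g_j(r)=\lambda_j^{-1}G(P_j,\lambda_jr,-\lambda_j^2)$ converge in $C^1_{\rm loc}$ to
\[
g(r)=\ip eP+r(\ip e\nu+a).
\]
By (b), $g_j\le0$ at $\bar r_j=\bar r(P_j,-\lambda_j^2)/\lambda_j$. Since $g_j(0)>0$, convexity gives $g_j'(0)<0$. Hence $\ip e\nu\le-a<0$, and $P+r_*\nu\in e^\perp$ for some $r_*>0$. As $g(r_*)=ar_*>0$, the function $g$ is positive on $[0,r_*]$, and so $\liminf\bar r_j>r_*$.

It follows that $B_r(P+r\nu)$ misses $\Sigma$ for some $r>r_*$. Thus $P$ is the only point of $\Sigma$ in the $S$-invariant ball $\overline B_{r_*}(P+r_*\nu)$, and therefore $SP\notin\Sigma$. By Theorem \ref{hopf}, $\Sigma$ is a hyperplane. It has multiplicity one, so $(c_0,t_0)$ is regular, a contradiction.

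\smallskip
\emph{Step 2: there is $P_0\in M_{t_0}\cap\partial B_{r_0}(c_0)$ such that $\nu_0=(c_0-P_0)/r_0$ satisfies $\ip{F_c}{\nu_0}+F_r\le0$ at $Y_0$.} Suppose not. Choose $(c_j,r_j,t_j)\in\cK$ converging to $Y_0$, and set
\[
f_j(c)=F(c,d_{t_j}(c),t_j),\qquad e=F_c(Y_0)/|F_c(Y_0)|.
\]
Since $\cM$ is closed and $|F_r|<|F_c|$ at $Y_0$, there are $\eta>0$ and $\ell\in(0,r_0/2)$ such that the following holds in $B_\ell(c_j)$ for all large $j$. The function $f_j$ is Lipschitz uniformly in $j$. It increases at rate at least $\eta$ in the direction $e$, and also along each minimizing segment, oriented away from $M_{t_j}$. Finally, $f_j\le0$ at cut points, by (a).

Fix $\ell'\ll\ell$ and then $0<\varepsilon\ll\eta\ell'$, and take $j$ so large that $-\varepsilon\le f_j(c_j)\le0$. For $w$ in the disc $D=\{w\perp e:|w|\le\ell'\}$, the line $c_j+w+\R e$ contains exactly one point $c(w)\in B_{\ell/2}(c_j)$ with $f_j=\varepsilon$, and $c(w)$ is continuous in $w$. This point is not a cut point. So its minimizing segment is unique and depends continuously on $w$. Follow that segment back to the point $c'(w)\neq c(w)$ where $f_j=f_j(c_j)$. Then $c'$ is continuous and $|c'(w)-c(w)|\le2\varepsilon/\eta\le\ell'$.

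Let $\pi$ be the projection to $e^\perp$. By Brouwer's theorem, the map $w\mapsto\pi(c(w)-c'(w))$ has a fixed point $w\in D$. For this $w$ we have $c'(w)\in c_j+\R e$, and so $c'(w)=c_j$ by monotonicity in the direction $e$. Thus the cut point $c_j$ is an interior point of a minimizing segment, a contradiction.

\smallskip
\emph{Step 3: reduction to a calculation at $P_0$.} Strict convexity of $r\mapsto F(P_0+r\nu_0,r,t_0)$ gives $F(P_0,0,t_0)>0$. By (b), the point $(P_0,t_0)$ is regular. The ball $B_{r_0}(c_0)$ is a limit of balls in $\Omega_{t_j}$, and the flow is smooth near $(P_0,t_0)$. So near $P_0$ this ball lies in $\Omega_{t_0}$. Hence $\nu_0=\nu$ and $r_0A\le1$ at $P_0$. Also $G=0$ and $G_r\le0$ at $(P_0,r_0,t_0)$. By (b) and strict convexity, for $(P,t)$ near $(P_0,t_0)$,
\begin{equation}\label{mono}
r\ge\bar r(P,t)\ \text{ and }\ G_r(P,r,t)\le0\quad\Longrightarrow\quad G(P,r,t)\le0,
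\end{equation}
and the last inequality is strict if $r>\bar r(P,t)$.

Suppose for the moment that $G_r(P_0,r_0,t_0)=0$. By the implicit function theorem, $\min_rG(P,r,t)$ is smooth near $(P_0,t_0)$. It is nonpositive by (b), and it vanishes at $(P_0,t_0)$. So the full differential of $G$ vanishes at $(P_0,r_0,t_0)$. Moreover $|\ip{F_c}{\nu}|=F_r<|F_c|$ there. Writing $F_c^\top$ for the tangential part of $F_c$, we have shown that at this point
\begin{equation}\label{degen}
G_r=0\quad\Longrightarrow\quad dG=0,\quad (1-r_0A)F_c^\top=0,\quad F_c^\top\neq0.
\end{equation}

Now let $s(P,t)$ be any smooth function on the flow with $s(P_0,t_0)=r_0$. Put $c=P+s\nu$ and $G^s=F(c,s,t)$. By \eqref{evol},
\begin{equation}\label{dc}
\nabla_ic=(1-sA)e_i+(\nabla_is)\nu,\qquad \Box c=(\Box s+s|A|^2)\nu+2A\nabla s.
\end{equation}
Suppose that a tangent vector $b$ at $(P_0,t_0)$ solves $(1-r_0A)b=2A\nabla s$, and put
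\[
\Lambda=\Box s+r_0|A|^2-\nabla_bs.
\]
Then $(\Box-\nabla_b)c=\Lambda\nu$ and $(\Box-\nabla_b)s=\Lambda-r_0|A|^2$ at $(P_0,t_0)$. With $s_i=\nabla_is$, the chain rule gives
\[
(\Box-\nabla_b)G^s=F_t-r_0|A|^2F_r-\sum_iD^2F(\xi_i,\xi_i)+\Lambda G_r.
\]
As $G_r\le0$, it remains to find $s$ and $b$ such that, at $(P_0,t_0)$,
\begin{equation}\label{goal}
\Lambda\ge0\qquad\text{and}\qquad(\Box-\nabla_b)G^s\ge0.
\end{equation}

\smallskip
\emph{Step 4: the case $r_0A<1$.} By \eqref{degen} we have $G_r<0$, so we can define $s$ implicitly by $G^s\equiv0$. The vector $b$ exists, and the second condition in \eqref{goal} is trivial. By \eqref{mono}, $s\le\bar r$, that is,
\begin{equation}\label{outside}
|X-c(P,t)|^2-s(P,t)^2\ge0\qquad\text{for all }X\in M_t.
\end{equation}

There is a point $P_1\ne P_0$ in $M_{t_0}\cap\partial B_{r_0}(c_0)$. Indeed, otherwise the contact points of the $c_j$ would converge to $P_0$, contradicting Lemma \ref{dich}. Let $S$ be the reflection exchanging $P_0$ and $P_1$. Let $h$ be the signed distance to its mirror, with $h(P_0)>0$. Note that $h(c_0)=0$.

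For $(X,t)$ near $(P_1,t_0)$, let $\Phi(X,t)$ be the left side of \eqref{outside}, with $P$ the nearest point of $M_t$ to $SX$. Then $\Phi$ is smooth, and $\Phi|_\cM$ has a local minimum at $(P_1,t_0)$. For $(X,t)=(P_1,t_0)$, the left side of \eqref{outside} is minimal at $P=P_0$. Hence $D\Phi(P_1,t_0)=2(P_1-c_0)$, which is a nonzero normal to the reflected hypersurface $SM_{t_0}$. By Lemma \ref{barrier}, the restriction of $\Phi$ to the smooth flow $SM_t$ satisfies $\nabla\Phi=0$ and $\Box\Phi\le0$ at $(P_1,t_0)$. This restriction is
\[
\Phi(SP,t)=|SP-c|^2-|P-c|^2=4h(P)\,h(c(P,t)).
\]
It follows that $\nabla(h\circ c)=0$ and $\Box(h\circ c)\le0$ at $(P_0,t_0)$. Therefore
\[
0\ge(\Box-\nabla_b)(h\circ c)=\Lambda\ip{Dh}{\nu}=-\Lambda\,h(P_0)/r_0,
\]
and $\Lambda\ge0$.

\smallskip
\emph{Step 5: the case where $\kappa=1/r_0$ is a principal curvature at $P_0$.} Let $E$ be its eigenspace. Over its tangent plane, $M_{t_0}$ is the graph of $\frac12A(w,w)+\frac16\nabla A(w,w,w)+O(|w|^4)$. This graph lies below $\partial B_{r_0}(c_0)$, which is the graph of $\frac\kappa2|w|^2+O(|w|^4)$. So the cubic term vanishes for $w\in E$. Since $\nabla A$ is symmetric, it vanishes on $E\times E\times E$.

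Choose a unit vector $v\in E$. If $G_r=0$, take $v=F_c^\top/|F_c^\top|$, as \eqref{degen} allows. The vector $\zeta$ dual to $\nabla A(v,v,\cdot)$ lies in $E^\perp$, so there is $\Gamma\in E^\perp$ with $(\kappa-A)\Gamma=\zeta$. Extend $v$ to a smooth unit tangent field on the flow with $\nabla_iv=\ip{e_i}{v}\Gamma$ at $(P_0,t_0)$. Put
\[
\phi=\ip{Av}{v}=\kappa+\ip{(A-\kappa)v}{v},\qquad s=1/\phi\ge\bar r.
\]
At $(P_0,t_0)$ we have $(A-\kappa)v=0$. Hence $\nabla\phi=\zeta$ and, by \eqref{evol},
\[
\Box\phi=\kappa|A|^2-4\ip\zeta\Gamma+2\ip{(\kappa-A)\Gamma}{\Gamma}=\kappa|A|^2-2\ip\zeta\Gamma .
\]
Since $\nabla s=-\zeta/\kappa^2\in E^\perp$, there is a solution $b\in E^\perp$ of $(1-r_0A)b=2A\nabla s$. In a principal frame,
\[
\Box s+r_0|A|^2=\frac{2\ip\zeta\Gamma}{\kappa^2}-\frac{2|\zeta|^2}{\kappa^3}
=\sum_{\kappa_i<\kappa}\frac{2\kappa_i(\nabla_is)^2}{1-r_0\kappa_i}=\nabla_bs.
\]
So $\Lambda=0$.

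If $G_r<0$, then $G^s$ has a local maximum at $(P_0,t_0)$ by \eqref{mono}, and \eqref{goal} follows. If $G_r=0$, then $\partial_tG^s=0$ and $\nabla G^s=0$ at $(P_0,t_0)$ by \eqref{degen}. Also $\nabla_vs=0$ and $\nabla_vc=0$ by \eqref{dc}. The function $P\mapsto G_r(P,s(P,t_0),t_0)$ therefore has derivative $-\kappa|F_c^\top|\neq0$ in the direction $v$. So it is nonpositive on one side of a smooth hypersurface of $M_{t_0}$ through $P_0$. On that side $G^s\le0$, by \eqref{mono}. The Hessian of $G^s$ at $P_0$ is thus nonpositive on a half-space of directions, and hence in all directions. This gives \eqref{goal}.
\end{proof}

We now apply this to a quadratic function $F$. The outcome is that the distance from the cut locus to a subspace cannot concentrate on small balls.

\begin{prop}\label{nonconc}
There is $\eta_0=\eta_0(n)>0$ with the following property. Let $\cM$ be admissible in $B_{20R}(0)\times(-100R^2,0)$, let $V$ be an affine subspace of codimension at least $2$, and let $0<\tau\le R$ and $0<\delta\le\eta_0R$. Suppose that, for some $\delta'\ge0$, every $(c,r,t)\in\hK_{8R}$ satisfies:
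\begin{enumerate}[label=(\roman*)]
\item $\dist(c,V)\le\delta$;
\item if $r\ge\tau$, then $\dist(c,V)\le\delta'$;
\item if $r<\tau$, then $\bar r\le2\tau$ at all regular points near $\overline B_r(c)\times\{t\}$.
\end{enumerate}
Then $\dist(c,V)\le2\delta'+C(n)(\tau/R)^2\delta$ on $\hK_R$.
\end{prop}

\begin{proof}
Let $x=x(c)\in V^\perp$ be the displacement of $c$ from $V$. Fix $Y_*=(c_*,r_*,t_*)\in\hK_R$. By (ii) we may assume $r_*<\tau$. Choose a unit vector $e\in V^\perp$ with $\ip{e}{x(c_*)}=|x(c_*)|$, and a time $t_1\in(t_*,0)$ with $t_1-t_*\le\tau^2$. For $\varepsilon>0$ and $\mu=2\delta/R^2$, define
\[
F=\ip ex+\frac{|x|^2}{4\delta}+\mu\big(10nr^2+\tau r-|c-c_*|^2+t-t_*\big)-\frac{\varepsilon}{t_1-t}.
\]
On the set $\mathcal D=\hK_{8R}\cap\{r\le2\tau,\ t<t_1\}$, the function $F$ attains its maximum at some $Y_0=(c_0,r_0,t_0)$. We claim that the three inequalities
\begin{equation}\label{interior}
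r_0<\tau,\qquad|c_0-c_*|<R,\qquad t_0>t_*-R^2
\end{equation}
cannot all hold.

Suppose they do. We apply Proposition \ref{mp} to $F-F(Y_0)$. The points occurring in its hypotheses (a) and (b) belong to $\mathcal D$, by \eqref{interior} and (iii). For unit $v$ we have $D^2F((v,1),(v,1))\ge(20n-2)\mu>0$. At $Y_0$, by (i),
\[
|F_c|\ge\tfrac12-4\eta_0,\qquad0<F_r\le2(20n+1)\eta_0 .
\]
So all the hypotheses hold if $\eta_0$ is small, and we obtain \eqref{mpineq}.

Write $\xi_i=(c_i,s_i)$. Then $\sum|c_i|^2\le2n+2r_0^2|A|^2+\sum s_i^2$. Since $\dim V^\perp\ge2$, some unit vector $v\in V^\perp$ is tangent to $M_{t_0}$ at $P_0$. The components $c_i^\perp$ of the $c_i$ in $V^\perp$ therefore satisfy
\[
\sum_i|c_i^\perp|^2\ge\sum_i\ip{c_i}{v}^2=|(1-r_0A)v|^2\ge(1-r_0|A|)_+^2 .
\]
Using also $F_t\le\mu$ and $F_r\ge20n\mu r_0$, we deduce from \eqref{mpineq} that
\[
0\le\mu\big(1+4n-(20n-4)r_0^2|A|^2\big)-\frac{(1-r_0|A|)_+^2}{2\delta}.
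\]
If $r_0|A|\ge\frac12$, the right side is at most $(2-n)\mu$, which is negative because $n\ge3$. If $r_0|A|\le\frac12$, it is at most $\delta^{-1}\big(2(1+4n)\eta_0^2-\frac18\big)$, which is negative for small $\eta_0$. This proves the claim.

On $\mathcal D$ we have
\[
F\le2|x|+C\mu\tau^2-\mu|c-c_*|^2-\mu(t_*-t)_+ .
\]
If the first inequality in \eqref{interior} fails, then $F(Y_0)\le2\delta'+C\mu\tau^2$. If one of the others fails, then $F(Y_0)\le2\delta+C\mu\tau^2-\mu R^2=C\mu\tau^2$. In either case
\[
|x(c_*)|-\frac{\varepsilon}{t_1-t_*}\le F(Y_*)\le2\delta'+C\mu\tau^2 .
\]
Let $\varepsilon\to0$.
\end{proof}

\section{Rotational Symmetry}\label{s:sym}

We begin with a converse of \eqref{rotbound} away from the spine. For $c\in V_0$ with $y(c)\neq0$, let $B^c$ be the ball of radius $\frac{1+\alpha}2|y(c)|$ about $c$. It contains the closure of the maximal ball of $\Omega_\cC$ centered at $c$, and $\rho$ is comparable to $|y(c)|$ on it.

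\begin{lem}\label{outer}
Suppose $\cM^j\to\cC$ and $V_j\to V_0$. Let $(c_j,r_j,t_j)\in\hK^j$ converge to $(c,r,t)$, where $r>0$ and $t\le0$. Then for large $j$,
\[
\dist(c_j,V_j)\le C\max_J\sup_{M^j_{t_j}\cap B^c}\big(|\ip J\nu|+r|\nabla\ip J\nu|\big),
\]
where $J$ runs over the rotation fields of $V_j$.
\end{lem}

\begin{proof}
After a scaling, and rigid motions tending to the identity, we may assume $r=1$ and $V_j=V_0$. Write $w=(y,z)$. The points of $\cC$ nearest to $c$ form the orbit on which $w$ equals $w_0=(\beta^2y(c),z(c))$. Fix a small ball $W$ about $w_0$. Near this orbit, $M^j_{t_j}$ is parametrized by
\begin{equation}\label{polar}
(\omega,w)\mapsto(\varphi_j(\omega,w)\,\omega,\ w),\qquad(\omega,w)\in\Sph^p\times W,
\end{equation}
where $\varphi_j\to\gamma|y|$ smoothly. For large $j$, all points of $M^j_{t_j}$ near $\overline B_1(c)$ lie in this piece. Since $\nu$ is the normalized gradient of $\varphi_j(x/|x|,w)-|x|$, we have
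\begin{equation}\label{rotgraph}
\ip J\nu=N_j\,J\varphi_j,\qquad\text{where }N_j\to\beta\text{ smoothly}.
\end{equation}
So it suffices to bound $a=x(c_j)$ by a multiple of $\eta=\|\nabla_\omega\varphi_j\|_{C^1(\Sph^p\times W)}$. Note that $a\to0$ by Lemma \ref{conv}.

Suppose $|a|>L\eta$, with $L$ a large constant. The squared distance to $c_j$ is
\[
g(\omega,w)=\varphi_j^2-2\varphi_j\ip\omega a+|a|^2+|w-w(c_j)|^2 .
\]
For large $j$ we have, in the product metric,
\begin{gather*}
\nabla_\omega g=-2\varphi_j\,(a-\ip\omega a\omega)+O(\eta),\qquad
\nabla^2_{\omega\omega}g=2\varphi_j\ip\omega a\,\mathrm{Id}+O(\eta),\\
\nabla^2_{\omega w}g=O(|a|),\qquad\nabla^2_{ww}g\ge\mathrm{Id}.
\end{gather*}
If $L$ is large, the first line shows that every minimum point of $g$ lies in the geodesically convex set $\{\ip\omega a\ge|a|/2\}\times W$. On this set $\nabla^2_{\omega\omega}g\ge|a|/C$. As $|a|$ is small, the full Hessian of $g$ is positive definite there. So $g$ has a unique minimum point, and it is nondegenerate. This contradicts Lemma \ref{dich}.
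\end{proof}

Next we study the linearized flow on $\cC$, namely
\begin{equation}\label{jacobi}
u_t=u_{\rho\rho}+\frac m\rho u_\rho+\Delta_zu+\frac1{\rho^2}\big(\alpha^{-2}\Delta_\omega+\beta^{-2}\Delta_{\omega'}+m\big)u .
\end{equation}
Only solutions with zero average in $\omega$ will occur. This is why the stability of the cone is irrelevant. Put $\sigma=1/(m+1)$.

\begin{lem}\label{linear}
Let $u$ solve \eqref{jacobi} for $0<\rho<\beta/2$, $|z|<\beta/2$ and $-1<t<0$. Suppose that $|u|\le1$ and that $u$ has zero average in $\omega$. Then there is a Killing field $Z$ of $\R^{n+1}$, with coefficients bounded by $C$, such that
\[
|u+\ip Z\nu|\le C(\rho+|z|+\sqrt{-t})^{1+\sigma}.
\]
\end{lem}

\begin{proof}
It suffices to prove the estimate in a fixed small neighborhood of $(0,0)$. On products of spherical harmonics of degree $i$ in $\omega$ and degree $l$ in $\omega'$, the operator in parentheses in \eqref{jacobi} acts as $-\lambda_{il}$, where
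\[
\lambda_{il}=m\Big(\frac{i(i+p-1)}p+\frac{l(l+q-1)}q-1\Big).
\]
Only $i\ge1$ occurs in $u$. We have $\lambda_{10}=0$ and $\lambda_{11}=m$, and $\lambda_{il}>m+2$ in all other cases with $i\geq1$. Decompose accordingly
\[
u=\sum_au_a\,\omega_a+\sum_{a,b}u_{ab}\,\omega_a\omega'_b+u',
\]
with bounded coefficients $u_a(\rho,z,t)$ and $u_{ab}(\rho,z,t)$.

For $\xi\in\R^{m+1}\setminus\{0\}$, the functions $u_a(|\xi|,z,t)$ and $u_{ab}(|\xi|,z,t)\,\xi_1/|\xi|$ are bounded solutions of the heat equation in $(\xi,z)$. The set $\{\xi=0\}$ has codimension at least $3$, so they extend smoothly across it, with interior derivative bounds up to $t=0$. The first is even in $\xi$ and the second is odd. Up to errors $O(\rho^2+|z|^2+|t|)$, Taylor's theorem shows that $u_a$ is an affine function of $z$, and that $u_{ab}$ is a constant multiple of $\rho$.

Let $\Psi(\rho,z,t)$ be the $L^2$ norm of $u'$ over $\Sph^p\times\Sph^q$. It is bounded. Wherever it is positive, it is smooth and satisfies
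\[
\Psi_t-\Psi_{\rho\rho}-\frac m\rho\Psi_\rho-\Delta_z\Psi+\frac{m+2}{\rho^2}\Psi\le0 .
\]
Fix $(z_0,t_0)$ near $(0,0)$. Since $(1+\sigma)(m+\sigma)=m+1+\sigma^2<m+2$, the function
\[
C_2\,\rho^{1+\sigma}+C_1(|z-z_0|^2+t_0-t)+\varepsilon\rho^{1-m}
\]
is a supersolution for $\rho\le1$ and $t\le t_0$, provided $C_2\gg C_1$. For suitable $C_1$ and $C_2$, it dominates $\Psi$ on the parabolic boundary of a cylinder of fixed size with top center $(0,z_0,t_0)$. It also dominates $\Psi$ near $\rho=0$. Applying the maximum principle and letting $\varepsilon\to0$ gives $\Psi(\rho,z_0,t_0)\le C\rho^{1+\sigma}$. Interior estimates at scale $\rho$ then give $|u'|\le C\rho^{1+\sigma}$.

Up to the stated error, we have found that $u=\ip{\omega}{a_0+L_1y+L_2z}$, with a bounded vector $a_0$ and bounded matrices $L_1,L_2$. On the other hand, the Killing field $Z=(a+Ly+L'z,\,-L^Tx,\,-L'^Tx)$ satisfies
\[
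\ip Z\nu=-\ip{\omega}{\beta a+\beta^{-1}Ly+\beta L'z}\qquad\text{on }\cC .
\]
Take $a=a_0/\beta$, $L=\beta L_1$ and $L'=L_2/\beta$.
\end{proof}

We can now show that symmetry improves on passing to a smaller scale.

\begin{prop}\label{improve}
There are $\theta\in(0,1)$ and $K<\infty$, depending only on $p,q,k$, with the following property. Suppose that $\cM^j\to\cC$, and that $\delta_j=\as(V_j,1)\to0$ for some affine subspaces $V_j$ of codimension $p+1$. Then for all large $j$ there is a rigid motion $T_j$, moving the points of $B_1(0)$ by at most $K\delta_j$, such that
\[
\as(T_jV_j,\theta)\le\tfrac12\delta_j .
\]
\end{prop}

\begin{proof}
It suffices to prove the conclusion along a subsequence, with $\theta$ and $K$ independent of the sequence. We may assume $\delta_j>0$. By Lemma \ref{conv}(d), $V_j\to V_0$. We compute in Euclidean coordinates in which $V_j=V_0$, chosen to converge to the standard ones.

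Let $\mathcal U$ be the domain in Lemma \ref{linear}. The cut point of $\cC$ corresponding to $P$ has norm at most $|P|/\beta$, which is less than $1$ on $\mathcal U$. By Lemma \ref{conv}(a) and \eqref{rotbound}, each rotation field $J$ of $V_j$ therefore satisfies $|\ip J\nu|\le\delta_j$ on $\cM^j$, for large $j$, over any part of $\mathcal U$ at positive distance from the spine. By \eqref{evol} and interior estimates, a subsequence of $\ip J\nu/\delta_j$ converges to a solution of \eqref{jacobi} on $\mathcal U$ that is bounded by $1$. Here and below, convergence is locally smooth and uniform up to $t=0$.

Write $\cM^j$ as in \eqref{polar}, and let $\bar\varphi_j$ be the average of $\varphi_j$ in $\omega$. By \eqref{rotgraph}, the functions $\beta(\varphi_j-\bar\varphi_j)/\delta_j$ converge to a function $u$ with zero average in $\omega$, and
\[
Ju=\lim_j\ip J\nu/\delta_j\qquad\text{for all }J.
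\]
In particular $|u|\le C$. Equation \eqref{jacobi} commutes with rotations, so the difference of its two sides, evaluated at $u$, is independent of $\omega$ and has zero average. Thus $u$ solves \eqref{jacobi}.

Lemma \ref{linear} now gives a Killing field $Z$ with bounded coefficients such that the solution $\hat u=u+\ip Z\nu$ of \eqref{jacobi} obeys $|\hat u|\le C(\rho+|z|+\sqrt{-t})^{1+\sigma}$. For small $\theta$, interior estimates at scale $\rho$ yield
\begin{equation}\label{decay}
|J\hat u|+\rho|\nabla J\hat u|\le C\theta^{1+\sigma}\qquad\text{in }Q_{16\theta},
\end{equation}
with $C$ independent of $\theta$.

Put $T_j=\exp(\delta_jZ)$ and $V_j'=T_jV_j$. The rotation fields of $V'_j$ are
\[
J'_j=(T_j)_*J=J+\delta_j[J,Z]+O(\delta_j^2).
\]
Since $\cC$ is invariant under $J$, we have $\ip{[J,Z]}{\nu}=J\ip Z\nu$ on $\cC$. Hence the functions $\ip{J_j'}{\nu}/\delta_j$ on $\cM^j$ converge to $J\hat u$.

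Let $\tau=\theta^2$. By Lemma \ref{outer} and \eqref{decay}, for large $j$,
\[
\dist(c,V_j')\le C\theta^{1+\sigma}\delta_j\qquad\text{for all }(c,r,t)\in\hK^j_{8\theta}\text{ with }r\ge\tau.
\]
Also $\dist(c,V_j')\le C\delta_j$ on all of $\hK^j_{8\theta}$. These two bounds and Lemma \ref{conv}(c) are the hypotheses of Proposition \ref{nonconc} with $R=\theta$, once $j$ is large. We conclude that
\[
\theta\,\as(V'_j,\theta)\le C\theta^{1+\sigma}\delta_j+C\theta^2\delta_j .
\]
It remains to choose $\theta$ with $2C\theta^\sigma\le\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega$ and $\Omega'$ be the sides of the flow. Fix a time $t_0<T$ and translate it to $0$. This does not change the blow-downs. For all large $R$, the flow rescaled by $R^{-1}$ is close to a rotation of $\cC$, and $\Omega$ corresponds to one of the two sides of that cone. If $p=q$, these sides are congruent. If $p\ne q$, they are not, and by continuity in $R$ the same one always occurs. So we can label $\Omega$ and $\Omega'$ in such a way that every sequence $R_j\to\infty$ has a subsequence along which, after an orthogonal transformation, the rescaled flows satisfy $\cM^j\to\cC$ with $\Omega$ as the chosen side.

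Put $\as(R)=\inf_V\as(V,R)$, the infimum being over affine subspaces of codimension $p+1$. It is attained for large $R$, by compactness. Lemma \ref{conv}(b) gives $\as(R)\to0$ as $R\to\infty$. Proposition \ref{improve} then shows, arguing by contradiction, that $\as(\theta R)\le\frac12\as(R)$ for all large $R$. Hence for large $R$,
\[
\as(R)\le2^{-i}\as(\theta^{-i}R)\to0\qquad\text{as }i\to\infty .
\]
So the centers $c$ of the elements of $\hK_R$ span an affine subspace of codimension at least $p+1$. As $R$ and $t_0$ are arbitrary, a single affine subspace $V$ of codimension $p+1$ contains all cut points of all $\Omega_t$, and all singular points.

No $\Omega_t$ contains a half-space, because $R^{-1}M_t$ subconverges to a rotation of $\cC$. So every minimizing segment extends to one that ends at a cut point. It follows that $\Omega_t$ is a union of balls centered on $V$. Therefore $\Omega$, and with it $\cM=\partial\Omega$, is invariant under the group $O(p+1)$ of isometries fixing $V$ pointwise.

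Now exchange $p$ with $q$ and $\Omega$ with $\Omega'$. We obtain an affine subspace $V'$ of codimension $q+1$ which contains the singular points, and about which the flow is $O(q+1)$-invariant. Choose coordinates in which one blow-down is $\cC$, with $\Omega$ corresponding to $\Omega_\cC$. By Lemma \ref{conv}(d), $V$ is parallel to $\{x=0\}$ and $V'$ is parallel to $\{y=0\}$. A translation makes them equal to these subspaces, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{minimal}]
The static flow defined by $M$ is integral and cyclic, and it is unit-regular by Allard's theorem. It has finite entropy, and its blow-downs are the tangent cones of $M$ at infinity. Apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
In this proof constants may depend on the flow. Restrict the flow to a neighborhood of $(0,0)$ where it is admissible, and label its sides as above, now using scales $R\to0$. By Proposition \ref{improve}, there are $\varepsilon,R_0>0$ with the following property. If $R\le R_0$ and $\as(V,R)\le\varepsilon$, then $\as(TV,\theta R)\le\frac12\as(V,R)$ for a rigid motion $T$ that moves $B_R(0)$ by at most $KR\,\as(V,R)$. By Lemma \ref{conv}(b), we may decrease $R_0$ so that $\as(V^0,R_0)\le\varepsilon$ for some $V^0$.

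Put $R_i=\theta^iR_0$. Iterating, we obtain subspaces $V^i$ with $\as(V^i,R_i)\le2^{-i}\varepsilon$. Moreover $V^{i+1}$ is obtained from $V^i$ by a rotation about $0$ of size $C2^{-i}$ and a translation of size $C2^{-i}R_i$. So the $V^i$ converge to a subspace $V$ with $\as(V,R_i)\le C2^{-i}$. Hence
\[
\as(V,R)\le CR^{\sigma'}\qquad\text{for }R\le R_0,\qquad\text{where }\theta^{\sigma'}=\tfrac12 .
\]
The other side gives a subspace $V'$ in the same way, after decreasing $\sigma'$ if necessary.

By Lemma \ref{conv}(d), $V$ and $V'$ are the two axes of every tangent flow. They determine the rotated cone, which is therefore unique. The estimate at singular points is contained in the bounds on $\as$ for the two sides. By Lemma \ref{conv}(a), for small $R$ the cut point of any regular point in $Q_R$ lies in $Q_{CR}$. The estimate at regular points now follows from \eqref{rotbound}.
\end{proof}

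\end{document}
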